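\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin={26mm,26mm},vmargin={30mm,35mm}]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\st}{\,:\,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Symp}{Symp}

\begin{document}

\title{Smoothing piecewise linear symplectic manifolds up to dimension six, with application to four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
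\maketitle

\begin{abstract}
We consider closed manifolds given by an atlas whose transition maps are piecewise linear and symplectic. We prove that, in dimension at most six, every such manifold carries a compatible smooth structure and a smooth symplectic form. This form is cohomologous to the piecewise constant one, and equal to it outside an arbitrarily small neighbourhood of the codimension-two skeleton. In higher dimensions, the same construction gives a smoothing away from the codimension-seven skeleton. In dimension four, the resulting symplectic manifold is independent of all choices, up to symplectomorphism. As a consequence, every obstruction to smooth symplectic structures on four-manifolds also obstructs piecewise linear symplectic atlases; for instance, $\CP^2\#\CP^2\#\CP^2$ has none.
\medskip\\
\textbf{Key words.} Piecewise linear symplectic manifolds, smoothing theory, Darboux charts, symplectic four-manifolds
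\medskip\\
\textbf{MSC2020.} 53D05, 53D35, 57R10, 57K43.
\end{abstract}

\section{Introduction}

Our purpose is to turn piecewise linear (PL) symplectic manifolds into smooth ones, without changing the underlying manifold or the cohomology class of the form. Such a procedure makes the tools of smooth symplectic topology, such as holomorphic curves and gauge theory, available in the PL category.

Let $P$ be a closed PL manifold of dimension $2n$. A PL symplectic form on $P$ is a family of constant symplectic forms on the top simplices of a triangulation, which agree on common faces and define an orientation \cite{BD}. Such a form $\omega$ has the \emph{Darboux property} if $P$ is covered by PL charts $\varphi$, with values in $\R^{2n}$, such that
\begin{equation}\label{eq:darboux}
\omega=\varphi^*\omega_0,\qquad \omega_0=\sum_{i=1}^n \dd p_i\wedge \dd q_i .
\end{equation}
Giving a form with this property amounts to giving an atlas whose transition maps are PL and symplectic. In contrast with the smooth case, the property has to be imposed as a hypothesis. It holds whenever $(P,\omega)$ triangulates a smooth symplectic manifold; see the introduction of \cite{BD}.

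Most of the work on PL symplectic topology, a programme that \cite{BD} attributes to Eliashberg, goes from smooth objects to PL ones. Gratza \cite{Gratza} approximates compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ by PL symplectic maps. Jauberteau, Rollin and Tapie \cite{JRT} and Rollin \cite{Rollin} approximate isotropic tori by polyhedral ones. Bertelson and Distexhe \cite{BD} approximate smooth symplectic forms by PL ones; they also compare smooth and PL volume forms, which takes care of surfaces.

Much less is known in the opposite direction. Rollin lists the smoothing of PL symplectic manifolds among the basic open problems of the subject \cite[Introduction]{Rollin}, and Bertelson and Distexhe raise the possibility that some smooth manifolds carry PL symplectic structures but no smooth one. Smoothings of some polyhedral Lagrangian surfaces in $\R^4$ were recently constructed in \cite{FirstProof}, see also \cite{AN}, but there the ambient structure is already smooth. Symplectomorphisms of class $C^1$ can be smoothed through generating functions \cite{Zehnder}; this relies on the continuity of the differential, which a PL map lacks. Two other natural methods also break down. An average of the constant forms that meet at a face may be degenerate, so one cannot simply mollify $\omega$. The vector field in Moser's argument is discontinuous along the skeleton, so it has no well-defined flow \cite{BD}. We are not aware of any smoothing theorem for PL symplectic manifolds of dimension at least four.

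Without a symplectic form, the problem is classical. The obstruction theory of Munkres and Hirsch--Mazur \cite{Munkres60,Munkres64,HM} proceeds by induction on the codimension of the faces, and shows that PL manifolds of dimension at most seven are smoothable; see \cite{Lange} for an equivariant version in dimension four. The low-dimensional input of this theory includes the theorems of Smale \cite{Smale} and Cerf \cite{Cerf} on diffeomorphisms of spheres.

\medskip

We solve here the smoothing problem for closed PL symplectic manifolds with the Darboux property in dimensions four and six, and we smooth them in any dimension away from the faces of codimension seven (Theorem~\ref{thm:existence}). The transition maps are arbitrary PL symplectic maps; in particular, they need not be close to linear ones. In dimension four we also prove that the outcome is canonical (Theorem~\ref{thm:uniqueness}). The induction on codimension is borrowed from the classical theory, and the theorems of Gromov on $\R^4$ \cite{Gromov} supply the symplectic input. The main new ingredient is to smooth the whole tangent cone of each face, in a way that is exactly invariant under the translations along this face. The local smoothings then fit together with no error term, and no estimate on Moser's flow is needed. The invariance also reduces the extension problem at a face of codimension $k$ to a family of problems in a symplectic space of dimension at most $k$. For $k\le5$ this dimension is at most four, which is what allows us to reach six-manifolds.

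\medskip

Section~\ref{sec:setting} introduces tangent cones and the notion of smoothing system, which lists the compatibility conditions required of the local smoothings. In Section~\ref{sec:global} we build a global smoothing from such a system and prove the two main theorems. They rely on existence and uniqueness results for systems, which are established independently in Section~\ref{sec:construction}. Section~\ref{sec:application} draws the consequences for four-manifolds. Appendix~\ref{sec:extension} contains the topological extension lemma that keeps the smooth structure compatible with the PL one.

\section{Setting}\label{sec:setting}

\subsection{PL Darboux manifolds}

We write $V$ for $\R^{2n}$ with the form $\omega_0$, and fix a primitive $\lambda$ of $\omega_0$. A map from a PL manifold to $\R^N$ is \emph{piecewise differentiable} (PD) if each point has a triangulated neighbourhood such that, on each closed simplex, the map is smooth with injective differential. A smooth structure on a PL manifold is \emph{compatible} if its charts are PD; for a closed manifold, this means that some subdivision is a smooth triangulation in the sense of Whitehead \cite{Whitehead}. A piecewise smooth form is a family of smooth forms on the simplices of a subdivision which agree on common faces. Such forms satisfy the Stokes formula, and closed ones define real cohomology classes by integration.

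\begin{definition}[PL Darboux manifold]\label{def:darboux}
A \emph{PL Darboux manifold} is a closed PL manifold $P$ of dimension $2n$ with a piecewise constant $2$-form $\omega$, such that each point has a neighbourhood with a PL homeomorphism $\varphi$ onto an open subset of $V$ satisfying \eqref{eq:darboux}. A triangulation $K$ of $P$ is \emph{adapted} if the closed star of each vertex has an injective map to $V$ that is affine on simplices and pulls $\omega_0$ back to $\omega$.
\end{definition}

Adapted triangulations exist. Indeed, cover $P$ by the interiors of finitely many compact polyhedra contained in chart domains, triangulate so that these polyhedra are subcomplexes and the charts are affine on their simplices, and subdivide until each star lies in one of them. Any subdivision of an adapted triangulation is adapted.

We fix an adapted triangulation $K$ with vertex set $I$, and identify each simplex with its set of vertices, so that $\codim\tau=2n+1-\mathrm{Card}(\tau)$. Let $(e_i)_{i\in I}$ be the canonical basis of $\R^I$. For $L>0$ we set
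\[
P_L:=\Big\{x\in[0,\infty)^I\st \sum_i x_i=L,\ \supp x\in K\Big\}.
\]
Barycentric coordinates identify $P$ with $P_1$. The form $\omega$ is given by an alternating form on the direction space of each top simplex. The same alternating forms define a form on $P_L$, and on the cones introduced below, which we still denote by $\omega$. The dilation $P_1\to P_L$ thus pulls $\omega$ back to $L^2\omega$.

\subsection{Tangent cones}

For $\tau\in K$, the tangent cone of $P$ along $\tau$ and the direction space of $\tau$ are
\begin{align*}
X_\tau&:=\Big\{x\in\R^I\st \sum_i x_i=0,\ x_i\ge0\text{ for }i\notin\tau,\ \tau\cup\supp x\in K\Big\},\\
T_\tau&:=\Big\{x\in\R^I\st \sum_i x_i=0,\ \supp x\subset\tau\Big\}.
\end{align*}
The space $T_\tau$ acts on $X_\tau$ by translations. The function $\nu_\tau(x):=\max_{i\notin\tau}x_i$ is invariant, and proper on $X_\tau/T_\tau$. We write $\tau i$ for $\tau\cup\{i\}$, with the understanding that $i\notin\tau$ and $\tau\cup\{i\}\in K$. We have
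\begin{equation}\label{eq:cones}
\{x\in X_\tau\st x_i>0\}=\{x\in X_{\tau i}\st x_i>0\},\qquad
\{\nu_\tau>R\}=\bigcup_{i\notin\tau}\{x_i>R\}\quad(R>0).
\end{equation}
If the sets $\{x_i>R\}$ and $\{x_j>R\}$ meet in $X_\tau$, then $\tau\cup\{i,j\}\in K$.

A \emph{linear chart} of $X_\tau$ is a linear map $\Phi:\R^I\to V$ that restricts to a homeomorphism $X_\tau\to V$ with $\Phi^*\omega_0=\omega$.

\begin{lemma}[Linear charts]\label{lem:linear}
Each $X_\tau$ has a linear chart. A linear chart of $X_\tau$ is also a linear chart of $X_\rho$ for every $\rho\supset\tau$.
\end{lemma}
\begin{proof}
The chart on the star of a vertex of $\tau$ is the restriction of a linear map $\Phi:\R^I\to V$. Near an interior point $b$ of $\tau$, the set $P_1$ coincides with $b+X_\tau$. Hence $\Phi$ is injective near the origin of $X_\tau$, and open there by invariance of domain. By homogeneity, it is a homeomorphism $X_\tau\to V$. The second assertion follows in the same way, since $X_\tau$ coincides with $b+X_\rho$ near a point $b\in T_\rho$ such that $b_i>0$ for all $i\in\rho\setminus\tau$.
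\end{proof}

A set $\Sigma\subset K$ is \emph{upward closed} if $\tau\in\Sigma$ and $\tau\subset\rho\in K$ imply $\rho\in\Sigma$.

\begin{lemma}[Boundedness]\label{lem:bounded}
Let $\Sigma$ be upward closed and $R>0$. For $\tau\in\Sigma$, let $f_\tau$ be a locally bounded $T_\tau$-invariant function on $X_\tau$, and assume that $f_\tau=f_{\tau i}$ on $\{x_i>R\}$. Then each $f_\tau$ is bounded. The same holds for functions defined almost everywhere.
\end{lemma}
\begin{proof}
The set $\{\nu_\tau\le R\}$ is compact modulo $T_\tau$, so $f_\tau$ is bounded on it. On its complement, use \eqref{eq:cones} and induction on $\codim\tau$.
\end{proof}

\subsection{Smoothing systems}

We now describe the local data from which a smoothing will be assembled.

\begin{definition}[Model]\label{def:model}
A \emph{model} of $\tau$ is a smooth symplectic structure on $X_\tau$ obtained by pulling back that of $V$ by a PD homeomorphism $\Psi:X_\tau\to V$ such that
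\[
\Psi(x+t)=\Psi(x)+j(t)\qquad\forall x\in X_\tau,\ \forall t\in T_\tau,
\]
where $j:T_\tau\to V$ is linear and $j^*\omega_0=\omega|_{T_\tau}$. We call $\Psi$ a \emph{chart} of the model.
\end{definition}

The translations by $T_\tau$ are symplectomorphisms of any model. The symplectic form $\Psi^*\omega_0$ of a model is piecewise smooth on $X_\tau$, and differs in general from $\omega$.

\begin{definition}[Smoothing system]\label{def:system}
Let $\Sigma\subset K$ be upward closed. A \emph{smoothing system} on $\Sigma$ is a family of models $(\cS_\tau)_{\tau\in\Sigma}$, with symplectic forms $\Omega_\tau$, such that the following holds for some $R>0$.
\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item\label{S:wall} If $\codim\tau\le1$, then $\cS_\tau$ is given by a linear chart. In particular, $\Omega_\tau=\omega$.
\item\label{S:compat} The structures $\cS_\tau$ and $\cS_{\tau i}$ coincide on $\{x_i>R\}$.
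\item\label{S:area} If $\codim\tau=2$, then $\int_D\Omega_\tau=\int_D\omega$ for every PL $2$-chain $D$ in $X_\tau$ whose boundary lies in $\{\nu_\tau>R\}$.
\end{enumerate}
We call $R$ a \emph{width} of the system. Any larger number is also a width.
\end{definition}

Iterating \ref{S:compat}, we obtain, for $\rho\supset\tau$,
\begin{equation}\label{eq:iterate}
\cS_\tau=\cS_\rho\quad\text{on }\{x_i>R\text{ for all }i\in\rho\setminus\tau\}.
\end{equation}
If $\codim\tau=2$, if $\Psi$ is a chart of $\cS_\tau$ and if $\Phi$ is a linear chart of $X_\tau$, the Stokes formula shows that \ref{S:area} is equivalent to
\begin{equation}\label{eq:exact}
\Psi^*\lambda-\Phi^*\lambda\ \text{ is exact on }\{\nu_\tau>R\}.
\end{equation}

\begin{definition}[Isomorphism of systems]\label{def:iso}
An \emph{isomorphism} between two systems $\cS$ and $\cS'$ on $\Sigma$ is a family of symplectomorphisms $H_\tau:(X_\tau,\cS_\tau)\to(X_\tau,\cS'_\tau)$, $\tau\in\Sigma$, such that $H_\tau$ commutes with the translations by $T_\tau$, is the identity if $\codim\tau=0$, and coincides with $H_{\tau i}$ on $\{x_i>R\}$ for some $R>0$.
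\end{definition}

By Lemma~\ref{lem:bounded}, an isomorphism has bounded displacement:
\begin{equation}\label{eq:displacement}
\sup_{x\in X_\tau}\ \max_{i\in I}|H_\tau(x)_i-x_i|<\infty\qquad\forall\tau\in\Sigma.
\end{equation}
We prove in Section~\ref{sec:construction} that systems exist up to codimension six (Proposition~\ref{prop:systems}), and that they are unique up to isomorphism up to codimension five (Proposition~\ref{prop:comparison}).

\section{Global smoothing}\label{sec:global}

\subsection{Construction}\label{sec:gluing}

Let $\cS$ be a system of width $R$ on $\Sigma$, and let $L>(2n+1)R$. For $\tau\in\Sigma$, set
\[
U_\tau:=\{x\in P_L\st x_i>R\text{ for all }i\in\tau\}.
\]
If $b$ is a point of the simplex $\tau$ of $P_1$, then $x\mapsto x-Lb$ is an open embedding $U_\tau\to X_\tau$. We use it to pull $\cS_\tau$ back to $U_\tau$. The result does not depend on $b$, because $\cS_\tau$ is invariant under $T_\tau$.

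The intersection $U_\tau\cap U_\rho$ is either empty or equal to $U_{\tau\cup\rho}$. By \eqref{eq:iterate}, the structures of $U_\tau$ and $U_\rho$ both restrict to that of $U_{\tau\cup\rho}$. We therefore get a compatible smooth structure and a smooth symplectic form $\Omega_L$ on $\bigcup_{\tau\in\Sigma}U_\tau$.

\begin{definition}[Standard smoothing]\label{def:standard}
The \emph{standard smoothing} associated with $(K,\cS,L)$ is the pullback of this smooth structure and of the form $L^{-2}\Omega_L$ by the dilation $P=P_1\to P_L$.
\end{definition}

\subsection{Existence}

\begin{theorem}[Smoothing]\label{thm:existence}
Let $(P,\omega)$ be a PL Darboux manifold of dimension $2n$ with an adapted triangulation $K$. Let $N_2$ and $N_7$ be neighbourhoods of the skeleta of $K$ of dimensions $2n-2$ and $2n-7$, respectively.
\begin{enumerate}[label=(\roman*)]
\item There is an open set $U\supset P\setminus N_7$ with a compatible smooth structure and a smooth symplectic form $\Omega$, such that $\Omega=\omega$ on $U\setminus N_2$.
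\item If $2n\le6$, one can take $U=P$, with moreover $[\Omega]=[\omega]$ in $H^2(P;\R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition~\ref{prop:systems} provides a system on the set $\Sigma$ of simplices of codimension at most $6$. Let $R$ be a width, and consider the standard smoothing for a large $L$.

A point of $P_L$ that lies in no $U_\tau$ with $\codim\tau\le k$ has at most $2n-k$ coordinates larger than $R$. Its image in $P_1$ is thus within distance $O(R/L)$ of the skeleton of dimension $2n-k-1$. For $k=6$, this shows that the smoothing is defined on $P\setminus N_7$ when $L$ is large. For $k=1$, it shows with \ref{S:wall} that $\Omega=\omega$ outside $N_2$. This proves (i).

Let now $2n\le6$, so that $\Sigma=K$, and let $L>(2n+1)R$ be arbitrary. The largest coordinate of any point of $P_L$ is at least $L/(2n+1)>R$, so the sets $U_\tau$ cover $P_L$. The cell dual to a simplex $\tau$ of codimension two is
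\[
D_\tau=\Big\{x\in P_L\st x_i=\max_{l\in I}x_l\text{ for all }i\in\tau\Big\}\subset U_\tau.
\]
On $\partial D_\tau$ the maximum is also attained by a coordinate outside $\tau$, so that $\nu_\tau>R$ there. Hence $\int_{D_\tau}\Omega_L=\int_{D_\tau}\omega$ by \ref{S:area}. The closed forms $\Omega_L$ and $\omega$ thus define the same cochain on the dual cell decomposition, which proves (ii).
\end{proof}

\begin{remark}[Convergence of the forms]
By Lemma~\ref{lem:bounded}, the forms $\Omega_\tau$ have bounded coefficients. As $L\to\infty$, the forms $\Omega$ therefore stay uniformly bounded on $P$, and converge to $\omega$ in every Lebesgue norm of finite exponent.
\end{remark}

\subsection{Uniqueness in dimension four}

\begin{theorem}[Independence of the choices]\label{thm:uniqueness}
Let $(P,\omega)$ be a PL Darboux manifold of dimension four. Consider two standard smoothings of $P$, each associated with an adapted triangulation, a system on all of its simplices, and an admissible value of $L$. Then they are symplectomorphic, by a map homotopic to the identity.
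\end{theorem}
\begin{proof}
We change in turn the parameter $L$, the system and the triangulation.

\medskip\noindent\emph{Step 1: the parameter.}
Fix $K$ and a system of width $R$, with charts $\Psi_\tau$. Let $Q\subset\R^I$ be the union of the $P_L$ for $L>(2n+1)R$, on which $L=\sum_ix_i$ is a function. On $\{x_v>R\}$ we use the chart $x\mapsto(\Psi_v(x-Le_v),L)$. By \ref{S:compat}, for an edge $vw$ we have $\Psi_v=\kappa_v\circ\Psi_{vw}$ on $\{x_w>R\}$ and $\Psi_w=\kappa_w\circ\Psi_{vw}$ on $\{x_v>R\}$, where $\kappa_v$ and $\kappa_w$ are symplectomorphisms between open subsets of $V$. With $j$ the linear map attached to $\Psi_{vw}$, the transition map is therefore
\[
(y,L)\mapsto\Big(\kappa_w\big(\kappa_v^{-1}(y)+L\,j(e_v-e_w)\big),L\Big),
\]
which is smooth. Thus $Q$ is a smooth manifold, $L$ is a proper submersion onto an interval, and the forms $L^{-2}\Omega_L$ are a smooth family of symplectic forms on its fibres. Their cohomology class is constant by the proof of Theorem~\ref{thm:existence}. Ehresmann's theorem and Moser's stability theorem \cite{Moser} then give symplectomorphisms between the fibres, which are homotopic to the dilations.

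\medskip\noindent\emph{Step 2: the system.}
Let $\cS$ and $\cS'$ be two systems on $K$. All simplices have codimension at most $4$, so Proposition~\ref{prop:comparison} gives an isomorphism $(H_\tau)$. Take $R$ valid for both systems and for the isomorphism, and let $C$ bound the displacements \eqref{eq:displacement}. For $L>(2n+1)(R+C)$, the sets $\{x_v>R+C\}$ cover $P_L$. On such a set we define
\[
h(x):=H_v(x-Le_v)+Le_v\in U_v.
\]
Where $x_v>R+C$ and $x_w>R+C$, both $H_v$ and $H_w$ can be replaced by $H_{vw}$, which commutes with the translation by $L(e_v-e_w)$. Hence $h:P_L\to P_L$ is well defined. It is a local symplectomorphism from the first smoothing to the second, and so a covering map. After rescaling to $P_1$, it moves points by $O(C/L)$. For $L$ large it is thus homotopic to the identity, and the covering has one sheet. Step 1 removes the restriction on $L$.

\medskip\noindent\emph{Step 3: the triangulation.}
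Two triangulations of $P$ have a common subdivision. It is therefore enough to show that, if $K'$ subdivides $K$, some standard smoothing for $K$ is also standard for $K'$. Let $\cS$ be a system of width $R$ on $K$. For $\tau'\in K'$, let $\tau\in K$ be its carrier, that is, the smallest simplex containing it. Both $X_{\tau'}$ and $X_\tau$ are the tangent cone of $P$ at an interior point of $\tau'$, and $T_{\tau'}\subset T_\tau$ under this identification. We may thus define a model of $\tau'$ by $\cS'_{\tau'}:=\cS_\tau$.

Since $\codim\tau\le\codim\tau'$, condition \ref{S:wall} holds. Let $\delta>0$ be the smallest nonzero barycentric coordinate in $K$ of a vertex of $K'$. If $\rho$ is the carrier of $\tau'i'$, the coordinates $x'$ on $X_{\tau'}$ and $x$ on $X_\tau$ satisfy $x_l\ge\delta x'_{i'}$ for all $l\in\rho\setminus\tau$. By \eqref{eq:iterate}, condition \ref{S:compat} then holds with width $R/\delta$. To check \ref{S:area}, let $\codim\tau'=2$. Either $\codim\tau\le1$, and then $\Omega_\tau=\omega$; or $T_{\tau'}=T_\tau$, and then $\nu_\tau>R$ wherever $\nu_{\tau'}$ is large enough. So $\cS'$ is a system, of some width $R'\ge R/\delta$.

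Finally, let $L>(2n+1)R'$. For a vertex $v'$ of $K'$ with carrier $\tau$, the set $\{x'_{v'}>R'\}$ is contained in $U_\tau$, and both smoothings are given on it by $\cS_\tau$. They therefore coincide.
\end{proof}

\section{Construction of smoothing systems}\label{sec:construction}

The models of the simplices that strictly contain $\tau$ determine a smooth symplectic structure on $\{\nu_\tau>R\}$, and we have to extend it to $X_\tau$. To do so, we compare these models with the ones given by a single linear chart of $X_\tau$. The comparison shows that the structure is standard at infinity, and the standard structure of $V$ is then used to fill the hole.

\subsection{Extension of equivariant symplectomorphisms}

We use the following two known results.
\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item\label{F:filling} Let $\phi$ be a symplectic embedding of the complement of a ball of $\R^4$ into $\R^4$, such that $\phi(w)\to\infty$ as $w\to\infty$. Then $\phi$ agrees outside a compact set with a symplectomorphism of $\R^4$. This is a case of Gromov's theorem on four-manifolds that are standard at infinity; see \cite{Gromov} and \cite[Theorem 9.4.2]{MS}.
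\item\label{F:contractible} For $r=1,2$, the group $\Symp_c(\R^{2r})$ of compactly supported symplectomorphisms is contractible. See \cite{Smale,Moser} for $r=1$, and \cite{Gromov} and \cite[Theorem 9.5.2]{MS} for $r=2$.
\end{enumerate}
Continuous families of symplectomorphisms can be smoothed using generating functions, so \ref{F:contractible} has the following usual consequence. Consider a smooth family in $\Symp_c(\R^{2r})$, with supports in a fixed compact set, parametrised by a collar of the boundary of a ball. Then its restriction to a smaller collar extends to the whole ball, again as a smooth family with supports in a fixed compact set.

\begin{lemma}[Extension from infinity]\label{lem:symplectic.extension}
Let $T\subset V$ be a linear subspace of codimension $k$, with $2\le k\le5$. Let $g$ be a smooth symplectic embedding into $V$ of the preimage of a neighbourhood of infinity in $V/T$. Assume that $g$ commutes with the translations by $T$, and that the induced map $\bar g$ on the quotient satisfies $\bar g(u)\to\infty$ as $u\to\infty$. If $k=2$, assume also that $g^*\lambda-\lambda$ is exact. Then there is a symplectomorphism of $V$ that commutes with the translations by $T$ and agrees with $g$ over a neighbourhood of infinity in $V/T$.
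\end{lemma}
\begin{proof}
The map $\bar g$ is injective and extends continuously to the point at infinity. By invariance of domain, it maps neighbourhoods of infinity onto neighbourhoods of infinity.

\medskip\noindent\emph{Step 1: normal form.}
We choose linear coordinates $(w,m,y,z)\in W\times\R^c\times\R^c\times Z$ on $V$, with $W$ and $Z$ symplectic, such that
\[
\omega_0=\omega_W+\sum_{l=1}^c\dd m_l\wedge\dd y_l+\omega_Z,\qquad T=\{w=0,\ m=0\}.
\]
Setting $2r:=\dim W$, we have $2r+c=k$ and thus $r\le2$. We restrict $g$ to the preimage of the connected set $N:=\{|w|>R\text{ or }|m|>R\}$, with $R$ large. By equivariance, $g=(\phi,\mu,y+\psi,z+\zeta)$ where $\phi,\mu,\psi,\zeta$ are functions of $(w,m)\in N$. The terms of $g^*\omega_0=\omega_0$ that involve $\dd y$ or $\dd z$ give $\dd\mu=\dd m$ and $\dd\zeta=0$. After composing $g$ with a translation, we can assume that $\mu=m$ and $\zeta=0$. The remaining terms read
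\begin{equation}\label{eq:reduced}
\phi^*\omega_W-\omega_W=\dd(\psi\cdot\dd m).
\end{equation}
Conversely, if a pair $(\hat\phi,\hat\psi)$ satisfies \eqref{eq:reduced} on $W\times\R^c$ and each $\hat\phi_m:=\hat\phi(\cdot,m)$ is a diffeomorphism of $W$, then it defines an equivariant symplectomorphism of $V$. We look for such a pair that equals $(\phi,\psi)$ outside a compact set.

The exactness hypothesis does not depend on the choice of primitive, and is not affected by translations. With $\lambda=\lambda_W-y\cdot\dd m+\lambda_Z$, where $\lambda_W$ and $\lambda_Z$ are primitives of $\omega_W$ and $\omega_Z$, we find
\begin{equation}\label{eq:eta}
\eta:=g^*\lambda-\lambda=\phi^*\lambda_W-\lambda_W-\psi\cdot\dd m .
\end{equation}
This closed form is exact on $N$: by hypothesis if $k=2$, and because $N$ is simply connected if $k\ge3$.

\medskip\noindent\emph{Step 2: extension of $\phi$.}
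We construct a smooth family $(\hat\phi_m)_{m\in\R^c}$ of symplectomorphisms of $W$ such that $\hat\phi=\phi$ outside a compact subset of $W\times\R^c$. There is nothing to do if $r=0$. If $(r,c)=(2,0)$, this is \ref{F:filling}. If $(r,c)=(1,0)$, the smooth Schoenflies theorem in the plane gives a diffeomorphism $\phi'$ of $W$ equal to $\phi$ near infinity. The compactly supported form $\phi'^*\omega_W-\omega_W$ has zero integral since $\eta$ is exact, so Moser's argument makes $\phi'$ symplectic by a compactly supported correction.

Assume now that $r\ge1$ and $c\ge1$. For $|m|>R$, the map $\phi_m$ is a proper symplectic embedding of $W$ into itself, hence a symplectomorphism. Let $B:=\{|m|\le R+3\}$, and fix $m_0$ with $|m_0|=R+1$. For $m\in B$ and $t\in[0,1]$, set $m_t:=m_0+t(m-m_0)$. Contracting \eqref{eq:reduced} with $m-m_0$ shows that the vector field generating $t\mapsto\phi_{m_t}$ is Hamiltonian, the Hamiltonian being, up to sign,
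\[
(m-m_0)\cdot\psi(\cdot,m_t)\circ\phi_{m_t}^{-1}.
\]
For some $R_1$, these functions are defined on $\{|w|>R_1\}$ for all $m\in B$ and all $t$. We multiply them by a cut-off function of $w$ that vanishes for $|w|\le R_1+1$ and equals $1$ for $|w|\ge R_1+2$.

For $R_2$ large, independent of $m\in B$, the curves $t\mapsto\phi_{m_t}(w)$ with $|w|\ge R_2$ stay in $\{|w|>R_1+2\}$, and so they are trajectories of the truncated vector field. At each time they cover the complement of a fixed compact set, in which all other trajectories are therefore confined. The truncated flow thus exists up to time $1$. Composing its time-one map with $\phi_{m_0}$ gives a smooth family $(\phi'_m)_{m\in B}$ of symplectomorphisms of $W$, with $\phi'_m(w)=\phi_m(w)$ for $|w|\ge R_2$.

For $R+1\le|m|\le R+3$, the symplectomorphisms $(\phi'_m)^{-1}\circ\phi_m$ are supported in $\{|w|\le R_2\}$. By \ref{F:contractible}, there is a smooth family $(\beta_m)_{m\in B}$ in $\Symp_c(W)$, with supports in a fixed compact set, which coincides with them for $|m|\ge R+2$. We set $\hat\phi_m:=\phi'_m\circ\beta_m$ for $m\in B$, and $\hat\phi_m:=\phi_m$ otherwise.

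\medskip\noindent\emph{Step 3: extension of $\psi$.}
We increase $R$ so that $\hat\phi=\phi$ on $N$. The form $\theta:=\hat\phi^*\lambda_W-\lambda_W$ on $W\times\R^c$ is closed on each slice $W\times\{m\}$. Integrating it along the rays of the slices, we can write $\theta=\dd s+a\cdot\dd m$ with $s$ and $a$ smooth on $W\times\R^c$. By \eqref{eq:eta}, we have on $N$
\[
(a-\psi)\cdot\dd m=\eta-\dd s=\dd f
\]
for some smooth function $f$, which is then locally constant on the slices. If $r\ge1$, each slice of $N$ is nonempty and connected, so $f$ is a smooth function of $m\in\R^c$ alone. If $r=0$, we cut $f$ off to get a smooth function on $\R^c$, unchanged near infinity. In both cases $\hat\psi:=a-\nabla f$ equals $\psi$ outside a compact set, and
$\dd(\hat\psi\cdot\dd m)=\dd\theta=\hat\phi^*\omega_W-\omega_W$.
\end{proof}

The next lemma provides the injectivity required in Lemma~\ref{lem:symplectic.extension}.

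\begin{lemma}[Injectivity near infinity]\label{lem:degree}
Let $k\ge2$ and let $F:\{u\in\R^k\st|u|>R\}\to\R^k$ be a local homeomorphism such that $|F(u)-u|\le C$. Then $F$ is injective on a neighbourhood of infinity.
\end{lemma}
\begin{proof}
If $|v|>R+C+1$, the closed ball of centre $v$ and radius $C+1$ lies in the domain of $F$ and contains $F^{-1}(v)$ in its interior. The linear homotopy to the identity shows that $F$ has degree $1$ over $v$ on this ball. The domain of $F$ is connected, so all the local degrees have the same sign, and $v$ has exactly one preimage.
\end{proof}

\subsection{Comparison of systems}

\begin{proposition}[Uniqueness of systems up to codimension five]\label{prop:comparison}
Let $\Sigma$ be an upward closed set of simplices of codimension at most $5$. Any two systems $\cS$ and $\cS'$ on $\Sigma$ are isomorphic. Moreover, the isomorphism can be chosen with the following property. If $\codim\tau=1$ and $\alpha$ is the pullback of $\lambda$ by a linear chart of $X_\tau$, then
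\begin{equation}\label{eq:wall}
H_\tau^*\alpha-\alpha=\dd f,\qquad\text{with $f$ piecewise smooth and $f=0$ on $\{\nu_\tau>R\}$.}
\end{equation}
\end{proposition}
\begin{proof}
We construct $H_\tau$ by induction on $k=\codim\tau$, increasing $R$ finitely many times along the way. For $k=0$ we take the identity, which is allowed by \ref{S:wall}.

Let $k=1$, and let $\Phi$ and $\Phi'$ be linear charts defining $\cS_\tau$ and $\cS'_\tau$. We choose linear coordinates $(p,q,z)$ on $V$ with $\omega_0=\dd p\wedge\dd q+\omega_Z$ and $\Phi(T_\tau)=\{p=0\}$. For a function $h$ of one variable, let $S_h(p,q,z):=(p,q+h(p),z)$. A linear symplectic map that fixes $\{p=0\}$ pointwise is of the form $S_h$ with $h$ linear. Since $\Phi'\circ\Phi^{-1}$ is linear and symplectic on each side of $\{p=0\}$, we infer that
\[
\Phi'\circ\Phi^{-1}=A\circ S_{h_0},\qquad h_0(p)=\gamma\max(p,0),
\]
for some $\gamma\in\R$ and some linear symplectic map $A$. Take a smooth function $h$ such that $e:=h-h_0$ is supported in $(-1,1)$ and has zero integral, and set
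\[
H_\tau:=\Phi^{-1}\circ S_e\circ\Phi .
\]
Then $\Phi'\circ H_\tau\circ\Phi^{-1}=A\circ S_h$ is a smooth symplectomorphism. The map $H_\tau$ commutes with $T_\tau$ and is the identity where $\nu_\tau$ is large. For the primitive $\lambda_0=-q\,\dd p+\lambda_Z$ we have $S_e^*\lambda_0-\lambda_0=-e(p)\,\dd p$, which is the differential of a function vanishing for $|p|\ge1$. Any $\alpha$ as in the statement equals $\Phi^*\lambda_0+\dd u$ with $u$ piecewise smooth, and $u\circ H_\tau-u$ vanishes where $H_\tau$ is the identity. This gives \eqref{eq:wall}.

Let now $2\le k\le5$. Take $R$ valid for both systems and for the maps already constructed, and let $C$ bound their displacements. The map $H_{\tau i}$ sends $\{x_i>R+C\}$ into $\{x_i>R\}$, which is a subset of $X_\tau$ by \eqref{eq:cones}. Where $x_i>R$ and $x_j>R$, both $H_{\tau i}$ and $H_{\tau j}$ equal $H_{\tau\cup\{i,j\}}$. These maps therefore combine into
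\[
H:\{\nu_\tau>R+C\}\to\{\nu_\tau>R\}\subset X_\tau .
\]
The map $H$ commutes with $T_\tau$, has bounded displacement, and is a local symplectomorphism from $\cS_\tau$ to $\cS'_\tau$ by \ref{S:compat}. We identify $X_\tau/T_\tau$ with $\R^k$ by a linear chart and apply Lemma~\ref{lem:degree} to the induced map. This shows that $H$ is injective where $\nu_\tau$ is large.

Let $\Psi$ and $\Psi'$ be charts of $\cS_\tau$ and $\cS'_\tau$, with linear maps $j$ and $j'$. By Witt's theorem, the isometry $j\circ(j')^{-1}$ extends to a linear symplectic map of $V$. Composing $\Psi'$ with it, we can assume that $j'=j$. The map $g:=\Psi'\circ H\circ\Psi^{-1}$ then satisfies the hypotheses of Lemma~\ref{lem:symplectic.extension} with $T=j(T_\tau)$, provided we check the exactness condition when $k=2$.

In that case, let $\alpha$ be the pullback of $\lambda$ by a linear chart of $X_\tau$. By Lemma~\ref{lem:linear} and \eqref{eq:wall}, we have $H^*\alpha-\alpha=\dd f_i$ on $\{x_i>R+C\}$, and the functions $f_i$ vanish on the overlaps of these sets. Hence
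\begin{equation}\label{eq:flux}
H^*\alpha-\alpha\ \text{ is exact on }\{\nu_\tau>R+C\}.
\end{equation}
We then write
\[
\Psi^*(g^*\lambda-\lambda)=H^*(\Psi'^*\lambda-\alpha)+(H^*\alpha-\alpha)-(\Psi^*\lambda-\alpha).
\]
All maps involved are smooth on each top-dimensional cone in this region, and the three terms are exact by \eqref{eq:exact} and \eqref{eq:flux}. The periods of $g^*\lambda-\lambda$ thus vanish.

Lemma~\ref{lem:symplectic.extension} now gives a symplectomorphism $\hat g$ of $V$, and we set $H_\tau:=(\Psi')^{-1}\circ\hat g\circ\Psi$. This map commutes with $T_\tau$ and equals $H$ where $\nu_\tau$ is large, which completes the induction.
\end{proof}

\subsection{Existence of systems}

\begin{proposition}[Existence of systems up to codimension six]\label{prop:systems}
There is a smoothing system on the set of simplices of $K$ of codimension at most $6$.
\end{proposition}
\begin{proof}
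We argue by induction on $k=\codim\tau$. For $k\le1$ we take any linear chart of $X_\tau$. Condition \ref{S:compat} then holds, because all the linear charts of a top simplex define the same structure.

Let $2\le k\le6$, and fix a linear chart $\Phi$ of $X_\tau$. The simplices $\rho\supsetneq\tau$ have codimension at most $5$ and carry two systems. The first consists of the models $\cS_\rho$ already constructed. The second is obtained by using $\Phi$ as a chart on every $X_\rho$, which Lemma~\ref{lem:linear} allows; conditions \ref{S:wall}--\ref{S:area} are obvious for it. Let $(H_\rho)$ be the isomorphism given by Proposition~\ref{prop:comparison}, and set
\[
G_\rho:=\Phi\circ H_\rho:(X_\rho,\cS_\rho)\to V .
\]
Each $G_\rho$ is a symplectomorphism. It is PD, being the composition of a chart of $\cS_\rho$ with a diffeomorphism of $V$, and it satisfies
\begin{equation}\label{eq:equivariance}
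G_\rho(x+t)=G_\rho(x)+\Phi(t)\qquad\forall t\in T_\rho.
\end{equation}
As in the previous proof, for $R$ large the maps $G_{\tau i}$ combine into a PD local homeomorphism $G:\{\nu_\tau>R\}\to V$. We show that, after restricting it to a smaller neighbourhood of infinity, $G$ extends to the chart of a model.

We identify $X_\tau$ with $V$ through $\Phi$, and write $V=\R^k\oplus\Phi(T_\tau)$. By equivariance,
\[
G(u,t)=(F(u),t+\psi(u))
\]
for $u$ near infinity in $\R^k$, with $F$ and $\psi$ piecewise smooth. On each top simplex where $G$ is smooth, its differential is invertible and is the identity on $\Phi(T_\tau)$. It induces the differential of $F$ on the quotient, so $F$ is PD. Let us check that $F$ satisfies the hypotheses of Lemma~\ref{lem:PD.extension} in Appendix~\ref{sec:extension}.

The Jacobian of the PD local homeomorphism $G$ has a constant sign, as its domain is connected. This sign is positive, because $G$ is the identity far inside each top-dimensional cone. Next, Lemma~\ref{lem:bounded} applied to $|G_\rho-\Phi|$ and to $\|(\mathrm{D}G_\rho)^{-1}\|$ shows that $F(u)-u$ and $(\mathrm{D}F)^{-1}$ are bounded. Finally, let $x\in X_\tau$ with $\nu_\tau(x)>R$, and let $u$ be its class in $X_\tau/T_\tau=\R^k$. Set $\rho:=\tau\cup\{i\notin\tau\st x_i>R\}$, so that $G=G_\rho$ near $x$. Fix a vertex $o\in\tau$, and let $\xi\in\R^k$ be the class of
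\[
\sum_{i\in\rho\setminus\tau}x_i(e_i-e_o)\in T_\rho .
\]
By \eqref{eq:equivariance}, $\mathrm{D}F\,\xi=\xi$ near $u$. Moreover $u-\xi$ is the class of $\sum_{i\notin\rho}x_i(e_i-e_o)$, where $0\le x_i\le R$, so it is bounded independently of $x$.

Lemma~\ref{lem:PD.extension} therefore gives a PD homeomorphism $\hat F$ of $\R^k$ equal to $F$ near infinity. Let $\chi$ be a smooth function supported in the domain of $\psi$ and equal to $1$ near infinity. The map
\[
\Psi(u,t):=\big(\hat F(u),t+\chi(u)\psi(u)\big)
\]
is the chart of a model $\cS_\tau$, with $j=\Phi|_{T_\tau}$. After increasing $R$, we have $\Psi=G_{\tau i}$ on $\{x_i>R\}$, which gives \ref{S:compat}. If $k=2$, set $\alpha=\Phi^*\lambda$. Then $\Psi^*\lambda-\alpha=H_{\tau i}^*\alpha-\alpha$ on $\{x_i>R\}$. The primitives in \eqref{eq:wall} vanish on the overlaps of these sets, so \eqref{eq:exact} holds, and with it \ref{S:area}.
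\end{proof}

\begin{remark}[Role of the hypotheses]\label{rem:hypotheses}
The Darboux property is used only through the existence of linear charts. The bound on the codimension is used only to ensure that $r\le2$ in Lemma~\ref{lem:symplectic.extension}. The vertices of a six-manifold have codimension six, but the construction of their models calls on that lemma only for simplices of codimension at most five.
\end{remark}

\section{Application}\label{sec:application}

In dimensions four and six, a smooth manifold cannot be symplectic in the PL sense only, once the Darboux property is required.

\begin{corollary}[Existence of smooth symplectic forms]\label{cor:smooth}
Let $M$ be a closed smooth manifold of dimension at most six. Assume that its underlying PL manifold carries a PL symplectic form $\omega$ with the Darboux property. Then $M$ carries a smooth symplectic form.
\end{corollary}
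\begin{proof}
Theorem~\ref{thm:existence} gives a symplectic form for some compatible smooth structure. In dimension at most six, any two compatible smooth structures are diffeomorphic \cite{Munkres60,HM,Cerf}.
\end{proof}

\begin{corollary}[Seiberg--Witten obstruction]\label{cor:taubes}
Let $M_1$ and $M_2$ be closed, connected, oriented smooth four-manifolds with $b^+(M_1)>0$ and $b^+(M_2)>0$. Then $M_1\#M_2$ has no PL symplectic atlas compatible with its PL structure and its orientation. In particular, $\CP^2\#\CP^2\#\CP^2$ has no PL symplectic atlas.
\end{corollary}
\begin{proof}
The form $\Omega$ of Theorem~\ref{thm:existence} equals $\omega$ on a nonempty open set, so it defines the same orientation. The diffeomorphism in the proof of Corollary~\ref{cor:smooth} can be taken to preserve orientation. By a theorem of Taubes \cite{Taubes}, however, $M_1\#M_2$ has no smooth symplectic form compatible with its orientation. For $\CP^2\#\CP^2\#\CP^2$, the opposite orientation is excluded as well, because it has no cohomology class of positive square.
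\end{proof}

The manifold $\CP^2\#\CP^2\#\CP^2$ has an almost complex structure and a class of positive square, so the classical obstructions do not rule it out.

\begin{corollary}[Invariants of PL symplectic four-manifolds]\label{cor:invariants}
Every PL symplectomorphism between PL Darboux manifolds of dimension four is homotopic to a smooth symplectomorphism between their standard smoothings. In particular, the first Chern class and the Gromov--Witten invariants of the standard smoothing are invariants of the PL symplectic structure.
\end{corollary}
\begin{proof}
A PL symplectomorphism is simplicial for suitable adapted triangulations. It then carries a standard smoothing of the source to a standard smoothing of the target, and Theorem~\ref{thm:uniqueness} applies.
\end{proof}

\section{Conclusion}

We proved that closed manifolds with a PL symplectic atlas can be smoothed symplectically up to dimension six, and canonically so in dimension four. The proof replaces each tangent cone by a translation-invariant smooth model, and uses the Darboux chart of the cone to recognise that the structure already built near its end is standard.

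Three questions are left open. In dimension eight and above we obtain a smoothing only away from the codimension-seven skeleton; going further by this method would require a substitute for \ref{F:filling} and \ref{F:contractible} in $\R^{2r}$ with $r\ge3$. We say nothing about PL symplectic forms that lack the Darboux property. Finally, our smooth form differs from $\omega$ near the codimension-two skeleton, and we do not claim that $(P,\omega)$ is an exact symplectic triangulation of its smoothing in the sense of \cite{BD}.

\appendix

\section{Extension of piecewise differentiable maps}\label{sec:extension}

For a general embedding of a neighbourhood of infinity in $\R^4$, the conclusion of the following lemma would require the four-dimensional Schoenflies conjecture. The hypothesis on $\xi$ avoids this, by making the image of the boundary of a large cube star-shaped. Here $|\cdot|$ denotes the supremum norm.

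\begin{lemma}[PD extension]\label{lem:PD.extension}
Let $F:\{u\in\R^k\st|u|>R\}\to\R^k$ be a PD map, and let $C>0$. Assume that, for each $u$ and for the differential $D$ of $F$ at $u$ on each $k$-simplex that contains $u$ and on which $F$ is smooth,
\begin{enumerate}[label=(\roman*)]
\item $|F(u)-u|\le C$, $\det D>0$ and $\|D^{-1}\|\le C$;
\item there is $\xi\in\R^k$ such that $|\xi-u|\le C$ and $D\xi=\xi$.
\end{enumerate}
Then there is a PD homeomorphism of $\R^k$ that equals $F$ outside a compact set.
\end{lemma}
\begin{proof}
Let $a>\max(R,C+2C^2)$ and $S:=\{|u|=a\}$. We triangulate the shell $\{a\le|u|\le2a\}$ so that $F$ is smooth on its simplices. Let $u$ belong to a $(k-1)$-simplex of $S$, and let $t_1,\dots,t_{k-1}$ be a basis of the direction space of this simplex such that $\det(u,t_1,\dots,t_{k-1})>0$. Let $D$ be the differential of $F$ at $u$ on the adjacent $k$-simplex of the shell. By (ii),
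\[
F(u)=D(u+b),\qquad b:=\xi-u+D^{-1}(F(u)-\xi),\qquad |b|\le C+2C^2<a .
\]
The vectors $t_l$ span a coordinate hyperplane, and the remaining coordinate of $u$ is $\pm a$. So $u+b$ and $u$ lie on the same side of this hyperplane, and
\begin{equation}\label{eq:star}
\det\big(F(u),Dt_1,\dots,Dt_{k-1}\big)=\det D\,\det(u+b,t_1,\dots,t_{k-1})>0 .
\end{equation}

By Whitehead's approximation theorem \cite[Theorem 9.6]{Munkres66}, there are a subdivision of $S$ and a map $F_0:S\to\R^k$, affine on its simplices, that is as close as we wish to $F$ in the $C^1$ norm of each simplex. We set $\hat F(0):=0$ and
\[
\hat F(u):=\begin{cases}
\dfrac{|u|}{a}\,F_0\Big(\dfrac{au}{|u|}\Big)&\text{if }0<|u|\le a,\\[3mm]
F(u)+\Big(2-\dfrac{|u|}{a}\Big)(F_0-F)\Big(\dfrac{au}{|u|}\Big)&\text{if }a\le|u|\le2a,\\[3mm]
F(u)&\text{if }|u|\ge2a .
\end{cases}
\]
This map is continuous. In the first region it is linear on the cones over the simplices of $S$, with positive determinant by \eqref{eq:star} if $F_0$ is close enough to $F$. In the second region it is smooth on the intersections of these cones with the simplices of the shell, and $C^1$-close to $F$ on each of them. For a good enough approximation, $\hat F$ is therefore PD with positive Jacobian everywhere.

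It remains to see that $\hat F$ is a homeomorphism. It is at bounded distance from the identity, hence proper and of degree $1$. Its differential is injective on each closed simplex, so each point is isolated in its fibre. The local degree at any point is at least $1$. Indeed, it can be computed at a nearby value that is attained nearby and lies outside the image of the $(k-1)$-skeleton, and all preimages of such a value count positively. The local degrees in a fibre add up to $1$, so each fibre is a single point. Thus $\hat F$ is a proper continuous bijection of $\R^k$.
\end{proof}

\end{document}
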